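# Localizing the Chern character of $\ell^1(G)$: the stronger Bass conjecture for all groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every discrete group $G$ we lift the Chern character of $\ell^1(G)$ to the elliptic summand of the algebraic cyclic homology of $\mathbb C[G]$. This proves the $\ell^1$ stronger Bass conjecture of Ji, Ogle and Ramsey for all groups and in all degrees. It also shows that the Bost assembly map is always rationally injective. The corresponding conjecture is proved for the group ring and for a wide range of rapid decay algebras.

## Introduction

Let $G$ be a discrete group. Summing the trace of an idempotent matrix over $\mathbb C[G]$ along a conjugacy class gives an invariant of its class in $K_0$. These invariants form the Hattori–Stallings trace. A conjugacy class is *elliptic* if its elements have finite order. The complex form of the Bass conjecture [Ba] says that the trace vanishes at all other classes.

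The trace is the lowest of the Chern characters $ch_n:K^t_n(A)\to HC^t_n(A)$. Ji, Ogle and Ramsey [JOR1] asked for the same vanishing in every degree, and for the rapid decay algebras
$$H_{\mathcal B,L}(G)=\Big\{\phi:G\to\mathbb C\ \Big|\ \sum_g|\phi(g)|f(L(g))<\infty\text{ for all }f\in\mathcal B\Big\}.$$
Here $L$ is a length function and $\mathcal B$ is a bounding class. The basic classes $\mathcal B_{min},\mathcal L,\mathcal P,\mathcal E,\mathcal B_{max}$ are generated by the constant, linear, polynomial, iterated exponential and arbitrary non-decreasing functions. The first gives $\ell^1(G)$ and the last gives $\mathbb C[G]$. The class $\mathcal P$ gives the algebra $H^{1,\infty}_L(G)$, which has the same $K$-theory as $\ell^1(G)$.

**Conjecture $\mathcal B$-SrBC.** *For each non-elliptic class $x$, the component of $ch_n:K_n^t(H_{\mathcal B,L}(G))\to HC_n^t(H_{\mathcal B,L}(G))$ at $x$ is zero.*

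The case $\mathcal B=\mathcal P$ is called **$\ell^1$-SrBC**, and the case $\mathcal B=\mathcal B_{max}$ is called **SrBC**.

The main theorem of [JOR1] proves $\ell^1$-SrBC for groups hyperbolic relative to subgroups with a polynomial conjugacy bound and a nilpotent periodicity operator. The sequel [JOR2] removes the conjugacy bound and treats semihyperbolic groups satisfying the nilpotency condition. The conjecture also follows from rational surjectivity of an assembly map; see [BCM] and the appendix to [JOR1].

In 2026 OpenAI proved the Bass conjecture for $\mathbb C[G]$ [OA1] and for $\ell^1(G)$ [OA2], for all $G$. The second theorem says that the trace of an idempotent over $\ell^1(G)$ is supported on finitely many elliptic classes. Both are statements about traces, that is, about degree zero. We treat all degrees, in unreduced homology, and we also describe the elliptic components.

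The paper is organized as follows. Section 1 pairs cyclic chains with differential forms on a space of step loops in the group. It also defines *tame* bounding classes. These include $\mathcal B_{min}$, $\mathcal L$, $\mathcal P$, and every countable class of subexponential functions containing $\mathcal P$. Section 2 shows that the constant form $1$ is equivariantly cohomologous, with strong estimates, to a form supported on loops that spend most of their time in a ball of fixed radius. In section 3.1 we deduce the main result.

**Theorem A.** *For every discrete group $G$ and every $n\ge0$ there is a homomorphism*
$$ch_n^{loc}:K_n^t(\ell^1(G))\to HC_n(\mathbb C[G]),$$
*natural in $G$, with the following properties.*

*(i) For each $K$-theory class there is a finite set of elliptic conjugacy classes, independent of $n$, which supports its image.*

*(ii) For every length function $L$ and every tame $\mathcal B$, the composition of $ch^{loc}_n$ with $HC_n(\mathbb C[G])\to HC_n^t(H_{\mathcal B,L}(G))$ is the Chern character of $K_n^t(H_{\mathcal B,L}(G))\cong K_n^t(\ell^1(G))$.*

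**Corollary B.** *Every discrete group satisfies $\ell^1$-SrBC, and $\mathcal B$-SrBC for every tame $\mathcal B$.*

The target of $ch_n^{loc}$ is algebraic. Hence $K_*^t(\ell^1(G))$ pairs with every cohomology class of $G$, whatever its growth. In section 3.2 this gives

**Theorem C.** *For every discrete group, the Bost assembly map $K_*^G(\underline EG)\to K^t_*(\ell^1(G))$ is rationally injective.*

This was known for large geometric classes of groups [La], [En]. For finitely presented groups it is asserted, by a different method, in Ogle's preprint [Og2]. We know of no published version of that preprint and do not use it.

Section 3.3 deals with rapidly growing weights.

**Theorem D.** *Let $L$ be proper. Suppose that $e^R$ and the growth function $\#\{g:L(g)\le R\}$ are dominated by members of $\mathcal B$. Then $\mathcal B$-SrBC holds for $(G,L)$. In particular SrBC holds for all groups, and $\mathcal B$-SrBC holds for finitely generated groups whenever $\mathcal E\subset\mathcal B$.*

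Thus for finitely generated groups the conjecture holds for all five basic classes. We do not prove it for every $\mathcal B$. Among countable classes containing $\mathcal P$, those left open have a member that is not subexponential but no member dominating $e^R$.

The one-forms of section 2.2 follow the plan of [OA2]. From there we take the averaging of Dirac masses on a sequence of time scales, the exponential selectors, the telescoping contractions, and the estimate of Pfaffians through Hilbert–Schmidt and order kernels. We iterate a single selection map in place of the prediction channels used there, and we prove all the estimates we need. The new step is to combine these forms into a localization theorem valid at every conjugacy class, including the identity. Theorem D uses the sparse-chain theorem of [OA1] as an input, and for $K_0(\mathbb C[G])$ it is a short consequence of that theorem.

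## 1. Cyclic homology of rapid decay algebras and forms on loops

### 1.1. Preliminaries

All tensor products are complete and projective, and all homology is unreduced. Put $\Omega^0A=A$ and $\Omega^mA=A^{\otimes(m+1)}\oplus A^{\otimes m}$. The two summands are spanned by the elements $a_0da_1\cdots da_m$ and $da_1\cdots da_m$. Let $b$ be the Hochschild boundary, and let
$$B(a_0da_1\cdots da_m)=\sum_{i=0}^m(-1)^{mi}da_i\cdots da_m\,da_0\cdots da_{i-1},\qquad B(da_1\cdots da_m)=0.$$
The group $HC^t_n(A)$ is the homology of $\mathrm{Tot}_n=\Omega^n\oplus\Omega^{n-2}\oplus\cdots$ under $b+B$. Projection to $A^{\otimes(n+1)}$ identifies it with the homology of Connes' complex $C^\lambda_*(A)$ [Lo].

A *periodic cycle* is a sequence $z=(z_m)$, with $m$ of fixed parity, such that $(b+B)z=0$. Its class in $HC_n^t(A)$ is represented by the image of $z_n$ in $C_n^\lambda(A)$, which we again call $z_n$.

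If $A$ is a Banach algebra, a chain $(z_m)$ is *entire* if $\|z_m\|\le C^{m+1}\lfloor m/2\rfloor!$ for some $C$. Entire chains form a complex, with homology $HE_*(A)$. The Chern character factors through a natural homomorphism $K_*^t(A)\to HE_*(A)$ [Co], [GS], [Me2].

Write $\sigma_1\ge\sigma_2\ge\cdots$ for the singular values of a compact operator. Recall that $\sigma_\nu(T)\le\|T\|_{HS}\,\nu^{-1/2}$, and that
$$\sigma_{i+j-1}(S+T)\le\sigma_i(S)+\sigma_j(T),\qquad \sigma_{i+j-1}(ST)\le\sigma_i(S)\sigma_j(T).$$
We use two consequences.

* If $k$ operators each satisfy $\sigma_\nu\le c\nu^{-e}$, their sum satisfies $\sigma_\nu\le k^{1+e}c\nu^{-e}$.
* If $k$ operators satisfy $\sigma_\nu\le c_i\nu^{-e_i}$, their product satisfies $\sigma_\nu\le k^e(\prod c_i)\nu^{-e}$, where $e=\sum e_i$.

### 1.2. Tame bounding classes

As in [JOR1], a *bounding class* is a set of non-decreasing positive functions on $[0,\infty)$. It contains $1$, and it is closed under positive rational combinations and, up to domination, under composition. The tensor powers of $H_{\mathcal B,L}(G)$ are the corresponding weighted $\ell^1$-spaces on the powers of $G$.

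**Definition 1.2.1.** A countable class $\mathcal B$ is *tame* if for each $f\in\mathcal B$ there are $f'\in\mathcal B$ and a sequence $c_m$ of subexponential growth such that, for all $m$ and all $x_i\ge0$,
$$f(x_1+\dots+x_m)\le c_m\max_if'(x_i).$$

The classes $\mathcal B_{min}$, $\mathcal L$ and $\mathcal P$ are clearly tame. So is any countable class of subexponential functions containing $\mathcal P$, because $f(mx)\le f(m^2)+f(x^2)$.

For a finitely generated group $\Gamma$ with word length $|\cdot|$, and for $c>0$, let $\ell^1_c(\Gamma)$ be the Banach algebra with norm $\sum|\phi(g)|e^{c|g|}$.

**Lemma 1.2.2.** *(i) $K^t_*(\ell^1(G))$ is the colimit of the groups $K^t_*(\ell^1_c(\Gamma))$, taken over finitely generated $\Gamma\le G$ and $c\to0$.*

*(ii) If $\mathcal B$ is tame, then $A=H_{\mathcal B,L}(G)$ contains each $\ell^1_c(\Gamma)$ continuously, and $K_*^t(A)\cong K_*^t(\ell^1(G))$.*

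*Proof.* Enlarging the generating set and decreasing $c$ gives contractive maps. Their Banach inductive limit is $\ell^1(G)$, so (i) is the continuity of $K$-theory [Bl].

Members of a tame class are subexponential, and $L$ is bounded on $\Gamma$ by an affine function of $|\cdot|$. This gives the inclusion in (ii). For $u\in A$, the weighted norms satisfy $\|u^m\|_f\le mc_m\|u\|_{f'}\|u\|_1^{m-1}$. So $1-u$ is invertible in $A$ whenever $\|u\|_1<1$. The dense Fréchet subalgebra $A$ is therefore inverse closed in $\ell^1(G)$, and the density theorem [Bo] applies. $\square$

### 1.3. Forms on loops

Until the end of section 3.1, $\Gamma$ is finitely generated, with left invariant word metric $d$. For $a=(a_0,\dots,a_m)\in\Gamma^{m+1}$ put
$$g=a_0\cdots a_m,\qquad \ell=\sum_i|a_i|,\qquad l_i=1+|a_i|,$$
and let
$$T_m=\{s\in\mathbb R^{m+1}: s_0\le s_1\le\dots\le s_m\le s_0+1\}.$$
Extend the indices by $a_{i+m+1}=a_i$ and $s_{i+m+1}=s_i+1$. Define $x_{-1}=1$ and $x_i=x_{i-1}a_i$.

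The pair $(a,s)$ determines a *loop* $\gamma:\mathbb R\to\Gamma$, equal to $x_i$ on $[s_i,s_{i+1})$. It satisfies $\gamma(u+1)=g\gamma(u)$. The durations $p_i=s_{i+1}-s_i$, for $0\le i\le m$, are barycentric coordinates on an $m$-simplex. We write $\partial_i=\partial/\partial s_i$.

**Definition 1.3.1.** A *form on loops* is a family $\eta=(\eta_a)$ of smooth, possibly inhomogeneous, forms on the sets $T_m$, such that:

(i) it is invariant under simultaneous translation of the $s_i$;

(ii) it is invariant under the shift $i\mapsto i+1$ of all indices;

(iii) its restriction to the face $p_i=0$ is the form belonging to the tuple in which $a_i$ and $a_{i+1}$ are multiplied together.

These conditions hold for any smooth construction that depends only on $\gamma$ and is unchanged by translations of $\Gamma$ and of time. Let $\iota$ be contraction with $-\sum\partial_i$, and put $D=d+\iota$. This is an odd derivation with $D^2=0$.

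We pair chains with forms, in the spirit of [GJP]. Orient $\Delta_m=\{0\le s_1\le\dots\le s_m\le1\}$ by $(-1)^mds_1\cdots ds_m$, and set
$$\langle a_0da_1\cdots da_m,\eta\rangle=\int_{\Delta_m}\eta_{(a_0,\dots,a_m)}\big|_{s_0=0},\qquad\langle da_1\cdots da_m,\eta\rangle=\int_{\Delta_m}\eta_{(a_1,\dots,a_m)}.$$

**Lemma 1.3.2.** *For a basis chain $w$ we have $\langle bw,\eta\rangle=\langle w,d\eta\rangle$ and $\langle Bw,\eta\rangle=\langle w,\iota\eta\rangle$.*

*Proof.* The first identity is Stokes' theorem. For the second, let $w=a_0da_1\cdots da_m$. The domains belonging to the $m+1$ terms of $Bw$ tile $T_m$ modulo integer translations. The signs $(-1)^{mi}$ give all of them the orientation $(-1)^{m+1}ds_0\cdots ds_m$. Integrating first in the direction of translation gives $\langle w,\iota\eta\rangle$. For $w=da_1\cdots da_m$ both sides vanish, since $\dim T_{m-1}=m$. $\square$

**Definition 1.3.3.** Write $\eta_a=\sum_I\eta_{a,I}\,ds_I$. The form $\eta$ is *$\delta$-small* if there is a constant $C$ such that, for all $m$, all $a\in\Gamma^{m+1}$ and all $I$,
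$$|\eta_{a,I}|\le C\,\delta^{|I|}\,\lfloor|I|/2\rfloor!\;e^{\delta(m+\ell)}.$$

A product of two $\delta$-small forms is $2\delta$-small. A form of bounded degree, with coefficients bounded by a polynomial in $m$, is $\delta$-small for every $\delta$.

Let $w$ be an entire chain over $\ell_c^1(\Gamma)$, and let $\eta$ be $\delta$-small with $\delta\le c$. Since $\Delta_m$ has volume $1/m!$,
$$|\langle w_m,\eta\rangle|\le C'(C_w\delta e^\delta)^m,\tag{1.3.4}$$
where $C_w$ depends only on $w$. So for $\delta$ small enough in terms of $w$, the pairing converges absolutely and
$$\langle(b+B)w,\eta\rangle=\langle w,D\eta\rangle.\tag{1.3.5}$$

Next we turn cochains into forms, using Whitney forms as in [Du]. For $I=\{i_0<\dots<i_n\}$, let $a_I\in\Gamma^{n+1}$ be the face of $a$ that retains the vertices $x_i$, $i\in I$. Put
$$\omega_I(p)=n!\sum_j(-1)^jp_{i_j}\,dp_{i_0}\cdots\widehat{dp_{i_j}}\cdots dp_{i_n}.$$
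A *cyclic cochain* of degree $n$ is a function $\varphi$ on $\Gamma^{n+1}$ that changes by the sign $(-1)^n$ under cyclic shift. No growth condition is imposed. Define
$$W_p(\varphi)=\sum_I\varphi(a_I)\,\omega_I(p).$$
This is a form on loops, with $\iota W_p(\varphi)=0$ and $DW_p(\varphi)=W_p(b\varphi)$. If $\varphi$ is bounded and $z$ is an entire cycle, then $\langle z,W_p(\varphi)\rangle=\varphi(z_n)$.

A *selector* on an open set of loops is another system of barycentric coordinates $p'_0,\dots,p'_m$. We require that they be smooth functions of $p$ with uniformly bounded first derivatives, compatible with shifts and faces, and that $p'_i=0$ on the face $p_i=0$. The vertex $x_i$ is *active* on the support of $p_i'$. The form $W_{p'}(\varphi)$ again satisfies $DW_{p'}(\varphi)=W_{p'}(b\varphi)$. At each point it involves only faces all of whose vertices are active.

Given two selectors, fibre integration along their linear homotopy gives
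$$W_{p''}(\varphi)-W_{p'}(\varphi)=DH(\varphi)+H(b\varphi),\qquad H(\varphi)=\sum_I\varphi(a_I)\,h_I.\tag{1.3.6}$$
The forms $h_I$ have degree $|I|-2$, and their coefficients are bounded in terms of $|I|$. The form $h_I$ vanishes unless each vertex in $I$ is active for $p'$ or for $p''$.

## 2. Localization at concentrated loops

Throughout this section $r$ is a large integer. The letter $C$ denotes constants depending only on $\Gamma$ and its generators, while $C_r$ may also depend on $r$. Let $V\le e^{Cr}$ be the cardinality of a ball of radius $r$. Put
$$\kappa_R(x,y)=\max\{0,\,1-d(x,y)/R\},\qquad\kappa=\kappa_r,\qquad\epsilon=r^{-1/10},\qquad N=r^{6/5}.$$
We regard $\kappa_R$ as an operator on functions on $\Gamma$, and write $\mathbf 1_x$ for the unit mass at $x$.

### 2.1. A selection map

Let $Z$ be a finitely supported subprobability on $\Gamma$, and let $q(Z)=\max_y\kappa Z(y)$. Define
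$$f=e^{N\kappa Z}-1,\qquad\xi=\frac{f}{(V+\|f\|_2^2)^{1/2}},\qquad\mathcal C(Z)=\xi^2.$$
Then $\mathcal C(Z)$ is a subprobability, supported within distance $r$ of the support of $Z$. It depends smoothly and equivariantly on $Z$.

**Lemma 2.1.1.** *(i) $\langle\mathcal C(Z),\kappa Z\rangle\ge q(Z)-2\epsilon$.*

*(ii) The derivative of $\xi$ in a direction $\dot Z$ satisfies $\|\dot\xi\|_2\le2N\|\dot Z\|_1$. If $\dot Z=\mathbf 1_x-\mathbf 1_{x'}$, then $\|\dot\xi\|_2\le3N\,d(x,x')/r$.*

*Proof.* Put $E=\kappa Z$ and $q=q(Z)$. In (i) we may assume $q>2\epsilon$. If $E(y)\le q-\epsilon$, convexity of the exponential gives $f(y)^2\le\epsilon^{-1}E(y)e^{2N(q-\epsilon)}$. Also $\sum_yE(y)\le V$.

So these points, together with the term $V$, contribute at most $2V\epsilon^{-1}e^{2N(q-\epsilon)}$ to $V+\|f\|_2^2$. The whole sum is at least $e^{2Nq}/4$. The ratio is at most $8V\epsilon^{-1}e^{-2N\epsilon}$, which is less than $\epsilon$ because $N\epsilon=r^{11/10}$. Hence $\langle\mathcal C(Z),E\rangle\ge(1-\epsilon)(q-\epsilon)$, and (i) follows.

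For (ii), note that $\xi$ is part of the normalization of the vector $(\sqrt V,f)$, and that $\dot f=N(f+1)\dot E$. Therefore
$$\|\dot\xi\|_2\le\frac{\|\dot f\|_2}{(V+\|f\|_2^2)^{1/2}}\le N\big(\|\dot E\|_\infty+V^{-1/2}\|\dot E\|_2\big).$$
In general both terms in the bracket are at most $\|\dot Z\|_1$. In the special case, $\dot E$ is bounded by $d(x,x')/r$ and is supported on at most $2V$ points. $\square$

### 2.2. One-forms with small curvature

If $g$ has finite order $o$, let $\bar P=o^{-1}\int_0^o\mathbf 1_{\gamma(u)}du$ be the occupation measure of the loop. If $g$ has infinite order, let $\bar P=0$. The *concentration* of the loop at radius $R$ is
$$Q_R=\langle\bar P,\kappa_R\bar P\rangle=\sum_ip_i\,\kappa_R\bar P(x_i).$$
It is a $0$-form on loops, and $|\partial_iQ_R|\le2$. Since $1-\kappa_R$ is a metric, the triangle inequality gives
$$\max_y\kappa_R\bar P(y)\le(1+Q_R)/2.\tag{2.2.1}$$

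**Proposition 2.2.2.** *For each sufficiently large $r$ there are $R$ and $t_0$ such that, for every $t\ge t_0$, there is a real one-form $\alpha$ on loops with the following properties.*

*(i) $\iota\alpha\ge\frac12(1-Q_R)-\frac1{20}-\frac{2\ell}{rt}$.*

*(ii) $|\alpha(\partial_i)|\le C_r\,l_i$.*

*(iii) The matrix $M_{ik}=d\alpha(\partial_i,\partial_k)/l_il_k$ satisfies $\sigma_\nu(M)\le r^{-1/4}\big((m+1+t)/\nu\big)^2$.*

*(iv) For fixed $a$, each derivative of $\alpha_a$ is bounded by a polynomial in $t$.*

*Proof.* **The construction.** Let $\beta_j=r^j$ for $0\le j\le100$, and $\beta_{j+1}=\beta_j^{5/4}$ for $j\ge100$. Let $J\ge100$ be least with $\beta_J\ge(rV)^8$. Then $J\le C\log r$. Put
$$t_0=\beta_J,\qquad R=4r\beta_J,\qquad T=rV,\qquad\tau_j=\beta_j/t\ \ (j\le J),\qquad\tau_{J+1}=\tau_J.$$
All the $\tau_j$ are at most $1$.

Fix a smooth even probability density $w\le1$ supported in $[-1,1]$. For $j\le J$ let $w_j(u)=\tau_j^{-1}w(u/\tau_j)$. Let $w_{J+1}$ be the unit mass at $0$, and let $w_{J+2}$ be the uniform probability on $[-T,T]$. Let $K_j$ be the compactly supported primitive of $w_j-w_{j+1}$. Then $|K_j|\le1$, and for $j\le J$ its support lies in $[-\tau_{j+1},\tau_{j+1}]$.

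We define families of subprobabilities on $\Gamma$, indexed by time $u$. Start from $P(u)=\mathbf 1_{\gamma(u)}$, and put
$$Y_j=\begin{cases}P,&j<100,\\X_{j-1},&j\ge100,\end{cases}\qquad Z_j=w_j*Y_j,\qquad X_j(u)=\mathcal C(Z_j(u))=\xi_j(u)^2.$$
Convolution is taken in time. Each family $Y$ satisfies $Y(u+1)=gY(u)$. Set
$$\alpha=\sum_{j=0}^{J+1}\alpha_j,\qquad\alpha_j=\int_0^1\big\langle\kappa X_j(u),\,d(K_j*Y_j)(u)\big\rangle\,du,$$
where $d$ is the differential in $s$.

These are forms on loops. For fixed $a$ they arise from a fixed number of convolutions at scales at least $1/t$, and from fixed smooth maps on fixed finite-dimensional spaces. This proves (iv).

**The contraction.** Let $\Phi_j=\int_0^1q(Z_j(u))\,du$. Contraction with $-\sum\partial_i$ acts on our families as $\partial/\partial u$. Hence
$$\iota\alpha_j=\int_0^1\langle\kappa X_j,\,w_j*Y_j\rangle\,du-\int_0^1\langle\kappa X_j,\,w_{j+1}*Y_j\rangle\,du.$$
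The first integral is at least $\Phi_j-2\epsilon$, by Lemma 2.1.1. The second is at most $\Phi_{j+1}$. For $j<99$ this is immediate. For $j\ge99$, periodicity and the evenness of $w_{j+1}$ allow us to rewrite it as $\int_0^1\langle Y_j,\kappa(w_{j+1}*X_j)\rangle\,du$, and $w_{j+1}*X_j=Z_{j+1}$. Therefore
$$\iota\alpha\ge\Phi_0-\Phi_{J+2}-2\epsilon(J+2).\tag{2.2.3}$$

We have $\int_0^1d(\gamma(u),\gamma(u+h))\,du\le|h|\ell$. Evaluating $\kappa Z_0(u)$ at $\gamma(u)$ thus gives $\Phi_0\ge1-\ell/(rt)$.

To bound $\Phi_{J+2}$, put $\bar\kappa(y',y)=o^{-1}\sum_{n=0}^{o-1}\kappa_R(g^ny',y)$, with $\bar\kappa=0$ if $g$ has infinite order. At most $V$ distinct points $g^ny'$ lie within distance $r$ of $y$. Hence
$$\frac1{2T}\sum_{n=-T}^{T-1}\kappa(g^ny',y)\le\bar\kappa(y',y)+\frac V{2T},$$
and so
$$\kappa Z_{J+2}(u)(y)\le\frac1{2r}+\int_u^{u+1}\sum_{y'}X_{J+1}(u')(y')\,\bar\kappa(y',y)\,du'.$$

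Each $y'$ in the support of $X_{J+1}(u')$ lies within distance $Jr$ of $\gamma([u'-2\tau_J,u'+2\tau_J])$. The total length of the jumps in this window has average $4\tau_J\ell$ over $u'$. Since $\bar\kappa$ is $1/R$-Lipschitz, replacing $y'$ by $\gamma(u')$ changes the integral by at most $(Jr+4\tau_J\ell)/R$. After the replacement the integral is at most $\kappa_R\bar P(y)$. By (2.2.1),
$$\Phi_{J+2}\le\frac{1+Q_R}2+\frac1r+\frac\ell{rt}.$$
Since $\epsilon J\to0$ as $r\to\infty$, (2.2.3) now gives (i).

**First derivatives.** For a function $h$ on $\mathbb R$, write $h^\natural(u)=\sum_n|h(u+n)|$. We have
$$\partial_i(h*P)(u)=\sum_nh(u-s_i-n)\big(\mathbf 1_{g^nx_{i-1}}-\mathbf 1_{g^nx_i}\big).\tag{2.2.4}$$
Let $\Lambda_j=3N/r$ for $j<100$, and $\Lambda_j=4N\Lambda_{j-1}$ for $j\ge100$. We claim that
$$\|\partial_i\xi_j(u)\|_2\le\Lambda_j\,l_i\,v_j(u-s_i),\tag{2.2.5}$$
where $v_j$ is a probability density on $\mathbb R/\mathbb Z$ bounded by $3/\tau_j$.

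For $j<100$, take $v_j=w_j^\natural$ and apply (2.2.4) and Lemma 2.1.1(ii). For $j\ge100$, take $v_j=w_j*v_{j-1}$. The claim then follows by induction from the same lemma, since $\|\partial_iX_{j-1}\|_1\le2\|\partial_i\xi_{j-1}\|_2$. Assertion (ii) follows from (2.2.4) and (2.2.5).

For $j=99+n$ with $n\ge1$, we have $\Lambda_j\Lambda_{j-1}\le r^{4n}$ and $\beta_j\ge r^{25n}$. Also $\beta_{j-1}\ge\beta_j^{4/5}$. Thus
$$\Lambda_j\Lambda_{j-1}\le\beta_j^{1/6},\qquad\frac{\beta_{j+1}}{\beta_j\beta_{j-1}}\le\beta_j^{-1/2}\qquad(j\ge100).\tag{2.2.6}$$

**The curvature.** Write $\mu=m+1$ and $\mathcal H=L^2([0,1]\times\Gamma)$. Let $\Xi_j:\mathbb R^\mu\to\mathcal H$ have columns $\partial_i\xi_j/l_i$. By (2.2.5),
$$\|\Xi_j\|_{HS}^2\le3\mu\Lambda_j^2/\tau_j.$$
For $j\le J$ we also have $\int_0^1(K_j^\natural)^2\le6\tau_{j+1}$. The contribution of $\alpha_j$ to $M$ is $H-H^{\mathsf T}$, where
$$H_{ik}=\frac1{l_il_k}\int_0^1\big\langle\partial_iX_j,\ \kappa\,\partial_k(K_j*Y_j)\big\rangle\,du,\qquad\partial_iX_j=2\xi_j\,\partial_i\xi_j.$$
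There are three cases.

*Case 1: $j<100$.* Here $H=2\,\Xi_j^*\Xi'$, where $\Xi'$ has columns $\xi_j\cdot\kappa\,\partial_k(K_j*P)/l_k$. By (2.2.4), such a column has $\ell^2(\Gamma)$-norm at most $K_j^\natural(u-s_k)/r$ at time $u$. So $\|\Xi'\|_{HS}^2\le6\mu\tau_{j+1}/r^2$. Since $\tau_{j+1}=r\tau_j$,
$$\sigma_\nu(H)\le CNr^{-3/2}\mu/\nu=Cr^{-3/10}\mu/\nu.$$

*Case 2: $100\le j\le J$.* Now $H=4\,\Xi_j^*\,\mathcal T\,\Xi_{j-1}$, where $\mathcal T$ is the operator on $\mathcal H$ with kernel
$$\xi_j(u)(y)\;\xi_{j-1}(u')(y')\sum_nK_j(u-u'-n)\,\kappa(y,g^ny').\tag{2.2.7}$$
Since $\kappa\le1$ and $\|\xi_j(u)\|_2\le1$, we get $\|\mathcal T\|_{HS}^2\le6\tau_{j+1}$. So $H$ is a product of three Hilbert–Schmidt operators, and (2.2.6) gives
$$\sigma_\nu(H)\le C\mu\,\Lambda_j\Lambda_{j-1}\Big(\frac{\tau_{j+1}}{\tau_j\tau_{j-1}}\Big)^{1/2}\nu^{-3/2}\le C\beta_j^{-1/12}\mu\,t^{1/2}\nu^{-3/2}.$$

*Case 3: $j=J+1$.* The same factorization holds, with $K_j(h)=\frac12\operatorname{sgn}(h)\max\{0,1-|h|/T\}$. Only $|n|\le T$ contributes to (2.2.7). On each of the triangles $u>u'$ and $u<u'$, the function $K_j(u-u'-n)$ is affine with coefficients bounded by $1$. Also $\kappa(y,g^ny')$ is a combination, with coefficients in $[0,1]$, of the $V$ permutation kernels $[g^ny'=ye]$, $|e|\le r$.

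So $\mathcal T$ is a sum of at most $CVT$ operators. Up to permuting $\Gamma$ and reversing time, each is a direct sum over $y$ of operators with kernels
$$[u>u']\,f_y(u)\,h_y(u'),\qquad\sum_y\|f_y\|_2^2\le1,\quad\sum_y\|h_y\|_2^2\le1.$$

Such a direct sum has $\sigma_\nu\le C/\nu$. To see this, for each $y$ cut $[0,1]$ into consecutive intervals on which $f_y^2+h_y^2$ has integral $1/\nu$, followed by one on which the integral is no larger. There are at most $2\nu$ cuts in all. The diagonal blocks have norm at most $1/\nu$, and the remaining part has rank at most the number of cuts.

Hence $\sigma_\nu(\mathcal T)\le C(VT)^2/\nu$. We have $(VT)^2\le\beta_J^{1/2}$, and $\Lambda_{J+1}\Lambda_J\le\beta_J^{1/4}$ by (2.2.6). Therefore
$$\sigma_\nu(H)\le C\beta_J^{-1/4}\mu\,t\,\nu^{-2}.$$

Only $\nu\le\mu$ matters, so in all three cases $\sigma_\nu(H)\le Cr^{-3/10}((\mu+t)/\nu)^2$. Summing the $2(J+2)$ matrices costs a factor of at most $CJ^3\le C(\log r)^3$. This proves (iii) for large $r$. $\square$

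### 2.3. The localizing form

We combine the forms belonging to different $t$ by the exponential formula familiar from equivariant localization [BGV, Ch. 7].

**Theorem 2.3.1.** *For every $\delta>0$ there are a radius $R$ and $\delta$-small forms $\Theta$ (odd) and $\chi$ (even) on loops, such that*
$$\chi=1-D\Theta\qquad\text{and}\qquad\operatorname{supp}\chi\subset\{Q_R\ge0.7\}.$$

*Proof.* Let $t_n=2^nt_0$, and let $\alpha^{(n)}$ be the form of Proposition 2.2.2 for $t=t_n$. Define one-forms $A(t)$ by $A(0)=0$, $A(t_n)=t_n\alpha^{(n)}$, and linear interpolation in $t$. Put $x=m+1+t_0+t$. On the set $\{Q_R<0.8\}$ we have
$$\iota A(t)\ge\frac t{20}-\frac{2\ell}r,\qquad|\dot A(t)(\partial_i)|\le C_rl_i.$$
The matrix $dA(t)(\partial_i,\partial_k)/l_il_k$ has $\sigma_\nu\le Cr^{-1/4}t\,(x/\nu)^2$. On the same set define
$$\Theta_\infty=\int_0^\infty\dot A(t)\,e^{-DA(t)}\,dt.$$

By Proposition 2.2.2(iv), the integral converges together with all its derivatives. The integrand is mapped by $D$ to $-\frac d{dt}e^{-DA(t)}$. Hence $D\Theta_\infty=1$.

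The coefficients of $(dA)^k/k!$ are Pfaffians of principal $2k\times2k$ submatrices. After the factors $l_i$ are removed, such a Pfaffian has absolute value at most
$$(\sigma_1\cdots\sigma_{2k})^{1/2}\le(Cr^{-1/4})^k\,x^{3k}/(2k)!.$$
For $0<\lambda\le1/40$ we use the inequalities
$$x^{3k}\le(3k)!\,\lambda^{-3k}e^{\lambda x},\qquad(3k)!\le8^kk!\,(2k)!,\qquad\prod_{i\in I}l_i\le\lambda^{-|I|}e^{\lambda\ell}.$$
Integrating in $t$, we obtain for $|I|=2k+1$
$$|\Theta_{\infty,a,I}|\le C_{r,\lambda}\,\big(Cr^{-1/4}\lambda^{-5}\big)^k\,k!\;e^{\lambda m+(\lambda+2/r)\ell}.$$
Choose $\lambda\le\delta/4$, and then $r$ large. Then $\Theta_\infty$ is $\delta/2$-small on its domain.

Let $\rho$ be a smooth function of $Q_R$, equal to $0$ for $Q_R\le0.7$ and to $1$ for $Q_R\ge0.75$. Put $\Theta=(1-\rho)\Theta_\infty$. Then $\chi=1-D\Theta=\rho+d\rho\wedge\Theta_\infty$. The coefficients of $d\rho$ are bounded, so both forms are $\delta$-small. $\square$

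## 3. The stronger Bass conjecture and assembly

### 3.1. The local Chern character

Take $R,\Theta,\chi$ from Theorem 2.3.1. Fix a smooth function $\psi:[0,1]\to[0,1]$, equal to $0$ on $[0,0.51]$ and to $1$ on $[0.55,1]$. On the set $\{Q_R>0.6\}$ define
$$p_i'=\frac{p_i\,\psi(\kappa_R\bar P(x_i))}{\sum_jp_j\,\psi(\kappa_R\bar P(x_j))}.$$
The denominator is at least $Q_R-0.55>0.05$, so $p'$ is a selector. It has the following property.

$$\textit{The $R$-ball about an active vertex carries more than half of $\bar P$.}\tag{3.1.1}$$

Since $\bar P$ is $g$-invariant, (3.1.1) also holds for the $g$-translates of active vertices. Any two such points are therefore at distance at most $2R$. So if all vertices of a face $a_I$ are active, its entries have length at most $2R$. The product of its entries also has length at most $2R$, and it has finite order.

In each degree there are only finitely many such tuples. Consequently $\chi W_{p'}(\varphi)$ is $2\delta$-small for **every** cyclic cochain $\varphi$, whatever its growth.

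Let $z$ be an entire cycle over $\ell_c^1(\Gamma)$, and take $\delta$ small in terms of $z$. The equation
$$\varphi(z_n^{loc})=\langle z,\chi W_{p'}(\varphi)\rangle$$
defines a chain $z_n^{loc}\in C_n^\lambda(\mathbb C[\Gamma])$, supported on the finite set just described. The required smallness of $\delta$ does not depend on $n$.

We have $D(\chi W_{p'}(\varphi))=\chi W_{p'}(b\varphi)$. By (1.3.5), $z_n^{loc}$ is a cycle. For the same reason, if $z$ is the boundary of an entire chain, then $z_n^{loc}$ is a boundary for all small $\delta$.

**Lemma 3.1.2.** *For small $\delta$, the class of $z_n^{loc}$ in $HC_n(\mathbb C[\Gamma])$ does not depend on any of the choices. It is natural for homomorphisms $f:\Gamma\to\Gamma'$ of finitely generated groups.*

*Proof.* The first statement is the case $f=\mathrm{id}$ of the second. Let $(\Theta_1,\chi_1,p^1)$ be data for $\Gamma$. Let $(\Theta_2,\chi_2,p^2)$ be the pullback to $\Gamma$ of data for $\Gamma'$. As $f$ is Lipschitz, all four forms are as small as we wish.

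Let $\varphi$ be a cyclic cocycle of $\Gamma'$, and write $W_i=W_{p^i}(f^*\varphi)$. We must show that $\langle z,\chi_1W_1\rangle=\langle z,\chi_2W_2\rangle$.

Each $\chi_iW_i$ is small and $D$-closed. We have
$$\chi_1W_1-\chi_1\chi_2W_1=D(\Theta_2\chi_1W_1),$$
and similarly with the indices exchanged. By (1.3.5), it suffices to compare $\chi_1\chi_2W_1$ with $\chi_1\chi_2W_2$. By (1.3.6), their difference is $D(\chi_1\chi_2H(f^*\varphi))$. It remains to show that $\chi_1\chi_2H(f^*\varphi)$ is small.

Consider a loop in the support of $\chi_1\chi_2$. The occupation measure of its image in $\Gamma'$ is $f_*\bar P$. By (3.1.1), if a vertex is active for either selector, then a ball of fixed radius about its image carries more than half of $f_*\bar P$. So the images of all active vertices, and of their $g$-translates, form a set of uniformly bounded diameter. Thus $H(f^*\varphi)$ involves only finitely many values of $\varphi$, and the form is small. $\square$

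**Lemma 3.1.3.** *For small $\delta$, the cycles $z_n$ and $z_n^{loc}$ are homologous in $C_*^\lambda(\ell^1_{c/2}(\Gamma))$.*

*Proof.* Let $\varphi$ be a bounded cyclic cochain of degree $n$. Apply (1.3.6) with $p''=p$, and use $1=\chi+D\Theta$. This gives
$$W_p(\varphi)-\chi W_{p'}(\varphi)=D\big(\Theta W_p(\varphi)+\chi H(\varphi)\big)+\Theta W_p(b\varphi)+\chi H(b\varphi).$$
Pairing with $z$ gives $\varphi(z_n-z_n^{loc})=\varphi(by)$, where $y$ is defined as follows. In the expansion of $z$, replace each basis chain $w$, with underlying tuple $a$, by
$$\sum_{|I|=n+2}\langle w,\ \Theta\,\omega_I(p)+\chi h_I\rangle\;a_I.$$

For $w$ of degree $m$ there are at most $(m+1)^{n+2}$ terms. The forms involved satisfy the bound of Definition 1.3.3 for $2\delta$, uniformly in $I$. A face has total length at most that of $a$. So the estimate (1.3.4) shows that $y$ converges absolutely with the weight $e^{c\ell/2}$. Bounded cyclic cochains separate the points of Connes' complex, and hence $z_n-z_n^{loc}=by$. $\square$

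*Proof of Theorem A and Corollary B.* We have constructed natural homomorphisms
$$K^t_n(\ell_c^1(\Gamma))\to HE_n(\ell^1_c(\Gamma))\to HC_n(\mathbb C[\Gamma]).$$
By Lemmas 1.2.2(i) and 3.1.2, they pass to the colimit and define $ch_n^{loc}$, naturally in $G$.

For every $n$, the cycle $z_n^{loc}$ is supported on the elliptic classes meeting the ball of radius $2R$ in $\Gamma$. This proves (i). Part (ii) follows from Lemmas 3.1.3 and 1.2.2(ii). The map $HC_n(\mathbb C[G])\to HC_n^t(H_{\mathcal B,L}(G))$ respects conjugacy classes, which gives the corollary. $\square$

### 3.2. The assembly map

We use the description of assembly in the appendix to [JOR1]. The Bost map $\mathcal A^1$ is the composition of a natural map $\mathcal A:K_*^G(\underline EG)\to K_*^t(\mathbb C[G])$ with the map induced by $\mathbb C[G]\subset\ell^1(G)$. By Theorem A.1 of that appendix and its proof, the Chern character gives a natural isomorphism
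$$K_n^G(\underline EG)\otimes\mathbb C\ \cong\bigoplus_{\langle g\rangle\text{ elliptic}}\ \bigoplus_{j\equiv n\ (2)}H_j(G_g;\mathbb C),\tag{3.2.1}$$
where $G_g$ is the centralizer of $g$. Under it, $ch_n\circ\mathcal A$ is the projection onto the terms with $j\le n$. These terms form the elliptic summand of $HC_n(\mathbb C[G])$.

In particular, the maps $ch_n\circ\mathcal A$ are jointly injective after complexification. Theorem C is therefore a consequence of the following identity.

**Theorem 3.2.2.** *$ch_n^{loc}\circ\mathcal A^1=ch_n\circ\mathcal A$ for every $G$ and $n$.*

*Proof.* Both sides are natural in $G$ and take values in the elliptic summand. By Theorem A(ii), they agree after mapping to $HC_n^t(H_L^{1,\infty}(G))$.

First let $G=\Lambda\times F$, where $F$ is finite cyclic and $\Lambda$ is the fundamental group of a finite locally CAT(0) complex. Then $\Lambda$ is torsion-free and linearly combable. So every class in $H^*(\Lambda;\mathbb C)$ has a representative of polynomial growth [Me1], [Og1].

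The algebra $\mathbb C[G]$ is a direct sum of copies of $\mathbb C[\Lambda]$. By [Bu], the cyclic cohomology of its elliptic summand is spanned by group cocycles on these copies and their images under powers of $S$. All these classes extend to $H^{1,\infty}_L(G)$. So the elliptic summand injects into $HC_n^t(H_L^{1,\infty}(G))$, and the identity holds for $G$.

Now let $G$ be arbitrary and let $g\in G$ have finite order. Leary [Le] shows that every finite simplicial complex receives a homology isomorphism from a finite locally CAT(0) cube complex. Hence each class in $H_j(G_g;\mathbb C)$ comes from a homomorphism $\Lambda\to G_g$, with $\Lambda$ as above. This homomorphism extends to the product of $\Lambda$ with the cyclic group generated by $g$. So (3.2.1) is spanned by classes coming from groups of the first kind, and naturality completes the proof. $\square$

### 3.3. Classes containing an exponential

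Assume the hypotheses of Theorem D, and let $A=H_{\mathcal B,L}(G)$. This algebra need not admit a holomorphic functional calculus. As in [Ka], we represent $K_*^t(A)$ by piecewise smooth families of idempotent or invertible matrices over compact polyhedra.

The Chern character of such a family is a periodic cycle $z$ with the following property, which is all we use. There are a bounded set $\mathcal K\subset A$ and a constant $C$ such that $z_m/(C^{m+1}m!)$ lies in the closed absolutely convex hull of the elementary tensors with entries in $\mathcal K$.

We need the following result. Let $E_j(Y)=\bigwedge^{j+1}\mathbb C^{(Y)}$ denote the chains of the full simplex on a set $Y$.

**Theorem 3.3.1** (sparse-chain theorem [OA1, §2]). *Let a countable group $H$ act on a countable connected simple graph of degree at most $\mathsf d\ge2$, freely on its vertex set $Y$. Let $K$ be an $H$-invariant subcomplex of the full simplex on $Y$, with finitely many orbits of simplices. Suppose that $K$ is generated by $j$-simplices whose vertex sets are connected in the graph. If $j\ge n_0(\mathsf d)$, then every invariant $j$-cocycle on $E_*(Y)$ vanishes on every cycle in $C_j(K)_H$.*

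The condition imposed on $j$ in [OA1, §3] is $(j+1)\mathsf d^{\lfloor4\mathsf d^2\sqrt j\rfloor+1}<2^j$. So one may take $n_0(\mathsf d)=100\,\mathsf d^6$.

Fix $n$. Call a tuple *$R$-short* if its entries have length at most $R$. Put
$$\mathsf d=2+\#\{g:L(g)\le(n+1)R\},\qquad k=50\,\mathsf d^6,\qquad m=n+2k.$$
Let $X_R$ be the cyclic subset of the cyclic bar construction of $G$ generated by the $R$-short tuples of degree $m$ whose product has infinite order. It contains all such tuples of lower degree, and $X_R\subset X_{R+1}$. All its tuples are $(m+1)R$-short.

**Lemma 3.3.2.** *The map $S^k:HC_m(X_R)\to HC_n(X_R)$ is zero.*

*Proof.* The cyclic homology of a cyclic set is the $S^1$-equivariant homology of its realization, and $S$ is cap product with the Euler class [Lo, Ch. 7]. It suffices to show that the $k$-th power of this class vanishes on $X_R$.

Let $G'$ be the subgroup generated by the elements of length at most $(n+1)R$. The Euler class of $X_R$ is pulled back from the cyclic bar construction of $G'$. So it suffices to show that $HC_{2k}(X_R)\to HC_{2k}(\mathbb C[G'])$ is zero. We treat one conjugacy class of $G'$ at a time, with representative $g$ of infinite order.

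Let $g^{\mathbb Z}$ be the subgroup generated by $g$. Put $Y=g^{\mathbb Z}\backslash G'$ and $H=G'_g/g^{\mathbb Z}$. Given a tuple with $a_0\cdots a_j=h^{-1}gh$, send it to the simplex with vertices $g^{\mathbb Z}ha_0\cdots a_i$, $0\le i\le j$. This defines a chain map from the summand of Connes' complex at $g$ to $E_*(Y)_H$. It realizes Burghelea's isomorphism with $H_*(H;\mathbb C)$ [Bu]: it is induced by an augmentation-preserving map between projective resolutions of $\mathbb C$ over $\mathbb C[H]$.

Join $y$ to $ye$ whenever $L(e)\le(n+1)R$. This makes $Y$ a connected graph of degree at most $\mathsf d$. A tuple of degree $2k$ in $X_R$ with an entry equal to $1$ maps to zero. Any other such tuple is, up to rotation, a face of codimension $n$ of an $R$-short tuple. It is then $(n+1)R$-short, so its vertex set is connected. Theorem 3.3.1 now applies. $\square$

*Proof of Theorem D.* Call a function of $R$ *moderate* if it is dominated by a member of $\mathcal B$. Call it *negligible* if its product with every moderate function is bounded. Moderate functions are closed under sums, products, exponentials and composition. In particular $m$ is moderate, and so is the number of tuples of degree at most $m+1$ in $X_R$.

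Suppose an integer matrix has its dimensions and entries bounded by $\mathsf N$. By Cramer's rule, each vector in its image has a preimage whose $\ell^1$-norm is at most $\mathsf N^{3\mathsf N}$ times as large. Hence, in $\mathrm{Tot}_*(X_R)$ and in degrees below $m$, a boundary of negligible norm bounds a chain of negligible norm.

Let $z$ be the non-elliptic part of a Chern character. Restrict $(z_m,z_{m-2},\dots)$ to $R$-short tuples. Since $\mathcal K$ is bounded in $A$, this changes it by a chain of negligible $\ell^1$-norm. The restricted chain therefore has negligible boundary. By the previous paragraph, a negligible correction turns it into a cycle of $\mathrm{Tot}_m(X_R)$.

Let $c_R\in\mathrm{Tot}_n(X_R)$ be the image of this cycle under $S^k$, which deletes the components of degree greater than $n$. By Lemma 3.3.2, $c_R$ is a boundary in $\mathrm{Tot}_*(X_R)$. It differs from $(z_n,z_{n-2},\dots)$ by a chain of negligible norm.

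It follows that $c_{R+1}-c_R=(b+B)y_R$, where $y_R\in\mathrm{Tot}_{n+1}(X_{R+1})$ has negligible norm. The tuples in $y_R$ have moderate length, so $\sum_{R\ge1}y_R$ converges in every weighted norm defined by $\mathcal B$. Therefore
$$(z_n,z_{n-2},\dots)=c_1+(b+B)\sum_{R\ge1}y_R$$
is a boundary over $A$.

For $\mathbb C[G]$, every class comes from a finitely generated subgroup, so SrBC holds for all $G$. $\square$
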